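\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}^1}
\newcommand{\T}{\mathsf{T}}
\newcommand{\tg}{\mathsf{t}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\wkto}{\rightharpoonup}
\newcommand{\wksto}{\overset{*}{\rightharpoonup}}
\allowdisplaybreaks[4]

\begin{document}

\title[Hidden interfaces in the Cahn--Hilliard limit]
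{Interfaces can vanish and reappear in the sharp interface limit of the Cahn--Hilliard equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the sharp interface limit of the Cahn--Hilliard equation is in general not a gradient flow of the perimeter. In a smooth bounded planar domain, we construct solutions which start from optimal profiles around smoothly converging interfaces and whose limit behaves as follows: three interfaces collapse to one in finite time, remain collapsed during a time interval, and then separate again. Hence \textit{i)}~the energy convergence hypothesis of Luckhaus--Sturzenhecker type can fail for the Cahn--Hilliard equation with smooth, well-prepared data, and \textit{ii)}~the perimeter of the limit need not be monotone in time. In particular, the varifold in the solution concepts of Chen and of Hensel and Stinson carries information about the future of the evolution which the phase does not. The proof combines a shooting argument with an energy estimate for a thin layer that remains valid when the thickness of the layer reaches zero.
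\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context and motivation}
The Cahn--Hilliard equation is the $H^{-1}$ gradient flow of an energy which $\Gamma$-converges to the perimeter~\cite{Modica}, and the Mullins--Sekerka flow is the $H^{-1}$ gradient flow of the perimeter. That the first flow approximates the second was derived formally by Pego~\cite{Pego}. It was proved by Alikakos, Bates and Chen~\cite{ABC}, for suitable data, as long as the limit is smooth. This paper is about what can happen afterward.

The main obstacle for a global theory is that several transition layers may converge to the same curve. They then cancel in the limit of the phase, but not in the limit of the energy. There are two established ways of dealing with such hidden interfaces.

The first is to assume that they do not occur, that is, that the approximate energies converge to the perimeter of the limit. The Gibbs--Thomson law then passes to the limit by a theorem of Luckhaus and Modica~\cite{LM}. This hypothesis was introduced for time discretizations by Luckhaus and Sturzenhecker~\cite{LS}, and it is commonly used for equations of Cahn--Hilliard type, see for instance~\cite{KL}. In the scheme of Sandier and Serfaty for the convergence of gradient flows~\cite{SS,Serfaty}, it is part of the desired conclusion: well-prepared solutions should stay well-prepared and converge to a curve of maximal slope of the limit energy. Le~\cite{Le} carried out this scheme for the Cahn--Hilliard equation under assumptions which include smoothness of the limit.

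The second way is to add a varifold to the unknowns, as in the work of Chen~\cite{Chen} (see also R\"oger~\cite{Roeger} for time discretizations). Hensel and Stinson~\cite{HS} developed a gradient flow formulation of this kind, in which the dissipated energy is the mass of the varifold, and proposed it as a description of Cahn--Hilliard limits.

This leaves a basic question. Is the varifold only a device of the proofs, or does the Cahn--Hilliard dynamics really create hidden interfaces from data that have none? We show that it does. Moreover, the hidden interfaces can become visible again, so that the perimeter of the limit increases.

\subsection{The two motion laws: Strong PDE formulation}
Let $\Omega\subset\R^2$ be a smooth bounded domain with outer normal~$n$. We use the quartic potential $W(z)=18z^2(1-z)^2$, normalized to have unit surface tension. Its optimal profile is $\phi_*(z)=\frac12(1+\tanh 3z)$. The Cahn--Hilliard equation is
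\begin{equation}\label{eq:CH}
\p_t\phi=\Delta w,\quad w=-\eps\Delta\phi+\frac1\eps W'(\phi)\ \text{ in }\Omega,
\qquad \p_n\phi=\p_nw=0\ \text{ on }\p\Omega .
\end{equation}
It generates a continuous semiflow on $H^1(\Omega)$, and solutions are smooth for $t>0$; see, e.g., \cite{Miranville}. We write
\[
\mu_\eps[\phi]:=\Big(\frac\eps2|\nabla\phi|^2+\frac1\eps W(\phi)\Big)\mathcal L^2\llcorner\Omega,
\qquad E_\eps[\phi]:=\mu_\eps[\phi](\Omega).
\]
Solutions satisfy
\begin{equation}\label{eq:CHenergy}
E_\eps[\phi(t')]+\int_t^{t'}\!\!\int_\Omega|\nabla w|^2=E_\eps[\phi(t)],\qquad 0\le t\le t'.
\end{equation}

The limit energy is $E[\chi]:=|\nabla\chi|(\Omega)$ for $\chi\in BV(\Omega;\{0,1\})$. In the Mullins--Sekerka flow one has $\p_t\chi=\Delta u$ and $\p_nu=0$, the potential~$u$ equals the curvature on the interface, and the interface meets $\p\Omega$ orthogonally. For solutions $\phi_j\to\chi$ of~\eqref{eq:CH} with $\eps=\eps_j\to0$, the energy convergence hypothesis reads
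\begin{equation}\label{eq:EC}
\int_0^{T_*}E_{\eps_j}[\phi_j(t)]\,dt\to\int_0^{T_*}E[\chi(t)]\,dt .
\end{equation}

\subsection{The mechanism assuming smoothly evolving geometry}
The following formal discussion is not used in the proofs. Consider configurations in a vertical channel for which the reflection $y\mapsto-y$ exchanges the two phases. The axis $\{y=0\}$ is then an interface on which $u=0$. Place two more interfaces at $y=\pm f(x,t)$ with $0<f\ll1$. Across the thin film $\{0<y<f\}$ the potential is almost linear, so that
\[
\p_tf=\frac{\p_x^2f}{f}+J,
\]
where $J$ is the flux arriving from outside. The diffusivity $1/f$ keeps the film flat relative to its thickness. A negative flux therefore makes the whole film collapse at one instant, and does not pinch it at a point. We generate the flux by a distant, slightly curved interface, which we call the driver. In a suitable domain, the mean flux is first negative and then positive.

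For fixed $\eps$, one expects that a thin film is annihilated during the first phase, while a thick film survives and grows back during the second. Since solutions depend continuously on the initial thickness, some intermediate film has grown back only partially at the final time. But a visible film has to follow the flux. The intermediate film must therefore have waited at thickness zero without losing its energy.

The difficulty is to prove that a visible film follows the flux however thin it is, for limits about which little is known beyond a global energy inequality.

\section{Main results and relation to previous works}

\subsection{Creation and reappearance of hidden interfaces}

\begin{theorem}[Vanishing and reappearing interfaces]\label{theo:main}
There exist a bounded, simply connected domain $\Omega\subset\R^2$ with $C^\infty$ boundary, a segment $\Sigma\subset\Omega$ of length one, and $T_*>0$ with the following property. For every $\eta>0$ there are times $0<t_1<t_2<t_3<T_*$, a sequence $\eps_j\to0$, and solutions $\phi_j$ of~\eqref{eq:CH} with $\eps=\eps_j$, converging in $C([0,T_*];L^2(\Omega))$ to a phase indicator~$\chi$, such that:
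\begin{itemize}[leftmargin=0.8cm]
\item[i)] \emph{(Smooth, well-prepared data)} The interface of $\chi(0)$ consists of five disjoint smooth curves which meet $\p\Omega$ orthogonally. We have $\phi_j(0)=\phi_*(d_j/\eps_j)$, where $d_j$ is the signed distance to an interface that converges smoothly to the one of~$\chi(0)$, and $E_{\eps_j}[\phi_j(0)]\to E[\chi(0)]$.
\item[ii)] \emph{(Almost constant energy)} $|\lim_jE_{\eps_j}[\phi_j(t)]-7|\le\eta$ for all $t\in[0,T_*]$.
\item[iii)] \emph{(Multiplicity three)} For a.e.\ $t\in(t_1,t_2)$, the segment $\Sigma$ is part of the interface of~$\chi(t)$, and
\[
\mu_{\eps_j}[\phi_j(t)]\wksto|\nabla\chi(t)|+2\Hm\llcorner\Sigma\qquad\text{as measures on }\overline\Omega .
\]
In particular, $E[\chi(t)]\le5+\eta$.
\item[iv)] \emph{(Reappearance)} $E[\chi(t)]\ge7$ for all $t\in[t_3,T_*]$.
\end{itemize}
\end{theorem}

The proof occupies Section~\ref{sec:construction}. Taking $\eta=1$ gives the following consequences.

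\begin{corollary}[The limit is not a gradient flow of the perimeter]\label{cor:main}
For the solutions of Theorem~\ref{theo:main}:
\begin{itemize}[leftmargin=0.8cm]
\item[i)] The energy convergence hypothesis~\eqref{eq:EC} fails along every subsequence.
\item[ii)] The function $t\mapsto E[\chi(t)]$ does not agree almost everywhere with a nonincreasing function. Thus $\chi$ is not a curve of maximal slope of $E$ in the sense of~\cite{AGS}, for any metric and any upper gradient.
\item[iii)] For a.e.\ $t\in(t_1,t_2)$, the evolution $\chi(t+\cdot)$ on $(0,T_*-t)$ is not the phase of any varifold solution with initial phase $\chi(t)$ in the sense of~\cite[Definition~1]{HS}.
\end{itemize}
\end{corollary}

\begin{proof}
The first two claims follow from items iii) and iv) of the theorem and the lower semicontinuity of the energy. The solutions of~\cite{HS} start from the canonical varifold of the initial phase. Their mass never exceeds the initial mass and bounds the perimeter from above. The perimeter would thus stay below $6$, contradicting item~iv).
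\end{proof}

\begin{remark}[Scope of the result]
By trivial extension, the corollary also holds in the cylinders $\Omega\times(0,1)^{d-2}$, $d\ge3$. The initial data are selected from a one-parameter family, and we do not claim that their behavior is generic. We also do not claim that $\chi$ violates the distributional form of the Mullins--Sekerka equations, since a hidden straight segment exerts no force. What fails is the gradient flow structure in terms of $\chi$ alone. Finally, the proof uses continuous dependence on the data at fixed~$\eps$. It does not decide whether the analogue of~\eqref{eq:EC} holds for minimizing movements.
\end{remark}

\subsection{On the relation to earlier results on multiplicity}
Cancellation of interfaces along stationary sequences is well known, see Sch\"atzle~\cite{Schaetzle} and the discussion in~\cite{RT}. For the Allen--Cahn equation, Bronsard and Stoth~\cite{BS} showed that a high multiplicity which is present in the initial data can persist. In Theorem~\ref{theo:main}, by contrast, the multiplicity is one initially and is raised by the unforced evolution.

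On the positive side, Stoth~\cite{Stoth} proved global convergence to the Mullins--Sekerka flow in spherical symmetry. Tonegawa~\cite{Tonegawa} proved that limit interfaces have integer multiplicity under a Sobolev bound on the chemical potential. Under a stronger bound, R\"oger and Tonegawa~\cite{RT} showed that curvature and potential vanish where the multiplicity is odd and at least three. This makes hidden interfaces very rigid. Our example satisfies these constraints by symmetry. To our knowledge, it is the first example of a failure of~\eqref{eq:EC} for the Cahn--Hilliard equation with well-prepared data.

Besides standard tools, the proof uses the discrepancy estimate of Chen~\cite{Chen} and Tonegawa's theorem. Both are recalled in Subsection~\ref{subsec:aux}. The splitting into times of small and large dissipation is borrowed from the weak-strong uniqueness proof of Fischer, Hensel, Laux and Simon~\cite{FHLS}. The extremality argument behind~\eqref{eq:support} is from~\cite[Proof of Theorem~1, Step~10]{HS}. The inf-convolution~\eqref{eq:envelope} is a variant of the Moreau--Yosida regularization~\cite{AGS}. We use it to subtract the energy of the driver from the global energy inequality, without knowing that the driver is smooth.

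\section{Construction of hidden interfaces}\label{sec:construction}

\subsection{Geometric setting and the linearized driver}
Fix a smooth function $b$ with $b=1$ on $[0,3]$, $b'>0$ on $(3,4)$, and $b=2$ on $[4,\infty)$. For some $\ell\in(4,5)$, the domain $\Omega$ is obtained from
\[
\{(x,y)\colon 0<x<b(|y|),\ |y|<7+\ell\}
\]
by rounding off the four corners within $\{|y|>10\}$. We do this so that $\Omega$ is smooth and symmetric under $y\mapsto-y$, and $\Omega\cap\{y>4\}$ is convex. The value of $\ell$ and the rounding are fixed in Lemma~\ref{lem:domain}. Put $\Omega^+:=\Omega\cap\{y>0\}$ and $\Sigma:=(0,1)\times\{0\}$.

We call $\phi$ \emph{symmetric} if $\phi(x,-y)=1-\phi(x,y)$. By uniqueness, \eqref{eq:CH} preserves this property, and then $w$ is odd in~$y$. Every symmetric $\chi\in BV(\Omega;\{0,1\})$ jumps along $\Sigma$, so that $E[\chi]=1+2|\nabla\chi|(\Omega^+)$. We work in the Hilbert space
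\[
X:=\{v\in H^1(\Omega^+)\colon v=0\text{ on }\Sigma\},\qquad(v,\psi):=\int_{\Omega^+}\nabla v\cdot\nabla\psi,
\]
with norm $\|\cdot\|$ and dual norm $\|\cdot\|_*$. Its elements are identified with their odd extensions.

Symmetric indicators with perimeter at most~$8$ satisfy
\begin{equation}\label{eq:interpolation}
\|\chi-\tilde\chi\|_{L^1(\Omega^+)}\le C\|\chi-\tilde\chi\|_*^{2/3}.
\end{equation}
Indeed, extend $F=\chi-\tilde\chi$ to a bounded odd $BV$ function on $\R^2$, and let $F_r$ be its mollification at scale~$r$. Then $\int|F|=\int F(F-F_r)+\int FF_r\le Cr+Cr^{-1/2}\|F\|_*$, and one optimizes in~$r$.

For $g\colon[0,2]\to[-1,1]$, let $\chi_g$ be the indicator of $\Omega^+\cap\{y>7-g(x)\}$. Given also $f\colon[0,1]\to[0,1]$, let $\chi_{f,g}$ be the symmetric function with
\[
\chi_{f,g}=\mathbf 1_{\{y<f(x)\}}+\chi_g\quad\text{in }\Omega^+ .
\]
Thus $f$ describes the film and $g$ the driver. We set $\chi_\flat:=\chi_{0,0}$, so that $E[\chi_\flat]=5$. For a function on an interval we write $\Lambda(f):=\int(\sqrt{1+f'^2}-1)\,dx$, with the usual extension to $BV$. We fix smooth cutoffs $\zeta_0(y),\zeta_1(y)\in[0,1]$ such that $\zeta_0=1$ for $y\le1$, $\zeta_0=0$ for $y\ge2$, $\zeta_1=1$ on $[5,9]$, and $\supp\zeta_1\subset(4,10)$.

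We next linearize the motion of the driver. For $\gamma\in L^2(0,2)$, define $U_\gamma\in X$ by $(U_\gamma,\psi)=\int_0^2\gamma\,\psi(\cdot,7)\,dx$ for all $\psi\in X$. Let $Y$ be the completion of $L^2(0,2)$ for the inner product $(\gamma,\tilde\gamma)_Y:=(U_\gamma,U_{\tilde\gamma})$. The embedding $H^1(0,2)\subset Y$ is dense and compact. Hence $Y$ has an orthonormal basis $(\gamma_n)_{n\ge0}$ such that
\begin{equation}\label{eq:eigen}
\int_0^2\gamma_n'\psi'\,dx=\lambda_n(\gamma_n,\psi)_Y=\lambda_n\int_0^2U_{\gamma_n}(\cdot,7)\,\psi\,dx
\quad\text{for all }\psi\in H^1(0,2).
\end{equation}
Here $\gamma_0$ is constant, $\lambda_0=0$, and $\lambda_n>0$ for $n\ge1$. By reflection at the vertical walls and elliptic regularity, the even periodic extensions of the $\gamma_n$ are smooth. The solutions of the linearized flow are $\gamma(t)=\sum_nc_ne^{-\lambda_nt}\gamma_n$.

Let $\omega\in X$ have minimal norm subject to $\omega(\cdot,7)=1$. Then $0\le\omega\le1$, $\omega=1$ for $y\ge7$, and $\omega=U_q$ with the smooth function $q:=\p_y\omega(\cdot,7^-)$. In particular,
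\begin{equation}\label{eq:q}
(q,\gamma)_Y=\int_0^2\gamma\,dx .
\end{equation}

\subsection{Three auxiliary results}\label{subsec:aux}
The first lemma provides a flux that changes sign.

\begin{lemma}[Choice of the domain]\label{lem:domain}
One can choose $\ell$ and the rounding such that there are two eigenfunctions with distinct positive eigenvalues and nonzero integrals.
\end{lemma}

\begin{proof}
The function $q$ does not depend on $\Omega\cap\{y>7\}$. Write $q=\sum_{i\ge0}q_i\cos(\xi_ix)$ with $\xi_i=i\pi/2$. We claim that infinitely many $q_i$ are nonzero. Otherwise, by unique continuation, $\omega$ agrees in $\Omega^+\cap\{y<7\}$ with the nonconstant entire harmonic function
\[
1+q_0(y-7)+\sum_{i\ge1}q_i\xi_i^{-1}\cos(\xi_ix)\sinh(\xi_i(y-7)).
\]
A suitable harmonic conjugate vanishes on the line $x=2$, so it equals $(x-2)\rho(x,y)$ with $\rho$ real analytic. By the Neumann condition it also vanishes on the right wall, hence $\rho(b(y),y)=0$ for $3<y<4$. Since $b-2$ vanishes to infinite order at $y=4$, so does $\rho(2,\cdot)$. Thus $\rho(2,\cdot)\equiv0$, and the conjugate has zero Cauchy data on a line. This is a contradiction.

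Pick $0<i<l$ with $q_iq_l\ne0$, and put $k:=q_l\cos(\xi_ix)-q_i\cos(\xi_lx)$. Then $k$ is $L^2$-orthogonal to $1$ and to~$q$. Let $N_\pm$ be the bilinear forms on traces at $y=7$ given by the Dirichlet integrals of the minimal extensions to $\Omega^+\cap\{\pm(y-7)>0\}$, where the lower extension vanishes on~$\Sigma$. Before rounding, the upper region is a rectangle and
\[
N_+(-q'',k)=q_iq_l\big(\xi_i^3\tanh(\xi_i\ell)-\xi_l^3\tanh(\xi_l\ell)\big).
\]
This is a nonconstant analytic function of $\ell$, while $N_-$ does not depend on~$\ell$. We may thus choose $\ell\in(4,5)$ with
\begin{equation}\label{eq:nondegenerate}
(N_++N_-)(-q'',k)\ne0 .
\end{equation}
The minimal Dirichlet integrals converge when rounded domains increase to the rectangle. By polarization, \eqref{eq:nondegenerate} persists after a sufficiently slight rounding.

Suppose that the assertion fails for this domain. By~\eqref{eq:q}, $q$ is then the sum of a constant and an eigenfunction $\gamma$, say with eigenvalue~$\lambda$. By~\eqref{eq:eigen}, the minimal extension of $-q''$ is $\lambda U_\gamma$. Hence $(N_++N_-)(-q'',k)=\lambda\int\gamma k\,dx=0$, contradicting~\eqref{eq:nondegenerate}.
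\end{proof}

From now on $\Omega$ is fixed. Combining the two eigenfunctions, we fix a smooth solution $\gamma(t)$ of the linearized flow with
\[
m(t):=\int_0^2\gamma(x,t)\,dx=A\big(e^{-\lambda t}-e^{-\lambda't}\big),\qquad0<\lambda<\lambda',
\]
where $A>0$ is such that $\max m=2$. There are times $0<\tau_-<\tau_0<\tau_+<T_*$ with
\begin{equation}\label{eq:m}
\dot m>0\text{ on }[0,\tau_0),\qquad\dot m<0\text{ on }(\tau_0,\infty),\qquad m(\tau_\pm)=1,\qquad m(T_*)=\tfrac12 .
\end{equation}
By \eqref{eq:eigen} and~\eqref{eq:q},
\begin{equation}\label{eq:mdot}
\dot m(t)=-\int_0^2q'\,\p_x\gamma(\cdot,t)\,dx .
\end{equation}

The second lemma describes time slices with small dissipation. Let $\eps_j\to0$, and let $\phi_j\in C^\infty(\overline\Omega)$ be symmetric with $\p_n\phi_j=0$ and bounded energies. Let $w_j:=-\eps_j\Delta\phi_j+W'(\phi_j)/\eps_j$ satisfy $\limsup_j\|w_j\|\le r$. Along a subsequence, $\phi_j\to\chi\in BV(\Omega;\{0,1\})$ in $L^2$, $w_j\wkto v$ in $X$, and
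\[
\mu_{\eps_j}[\phi_j]\wksto\mu,\qquad
\T_j:=\mu_{\eps_j}[\phi_j]\,\mathrm{Id}-\eps_j\nabla\phi_j\otimes\nabla\phi_j\,\mathcal L^2\wksto\T
\qquad\text{on }\overline\Omega .
\]
We call $(\chi,v,\mu,\T)$ a \emph{limit state with bound~$r$}. Limit states have three properties.

\begin{itemize}[leftmargin=0.8cm]
\item[(a)] By Chen's estimate~\cite[Theorem~3.6]{Chen}, the positive part of the discrepancy $\frac{\eps_j}2|\nabla\phi_j|^2-W(\phi_j)/\eps_j$ tends to zero in $L^1(\Omega)$. This only needs the Neumann condition and bounds for the energy and for $\|w_j\|_{L^2}$. The eigenvalues of $\T_j$ are the energy density and minus the discrepancy. Hence $\T$ is positive semidefinite and $\mu\le\operatorname{tr}\T\le2\mu$ on~$\overline\Omega$.

\item[(b)] Tonegawa's theorem~\cite[Theorem~1]{Tonegawa} applies in dimension $d$ when the energies are bounded and the potentials are bounded in $W^{1,p}$ with $p>d/2$; here $p=d=2$. It states that the discrepancy vanishes locally and that the limit varifold is integral, with odd density precisely on the reduced boundary of $\{\chi=1\}$, up to null sets. Thus, in $\Omega$,
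\begin{equation}\label{eq:integral}
\mu=\theta\,\Hm\llcorner M,\qquad\T=\tg\otimes\tg\,\mu,\qquad\theta\in\mathbb N,
\end{equation}
where $M$ is rectifiable with unit tangent $\tg=(\tg_x,\tg_y)$. After even reflection at an open vertical wall segment, the density on the wall is even. Hence \eqref{eq:integral} also holds on these segments.

\item[(c)] There is a signed measure $\varsigma\ge-2|v|\,\Hm\llcorner\p\Omega$ on $\p\Omega$ such that
\begin{equation}\label{eq:stress}
\int_{\overline\Omega}\nabla B:d\T=\int_\Omega\chi\,\nabla\cdot(vB)+\int_{\p\Omega}B\cdot n\,d\varsigma
\qquad\text{for all }B\in C^1(\overline\Omega;\R^2).
\end{equation}
Indeed, $\nabla\cdot\T_j=w_j\nabla\phi_j$. So \eqref{eq:stress} holds for each $j$ with the boundary density $\frac{\eps_j}2|\nabla\phi_j|^2+W(\phi_j)/\eps_j-\phi_jw_j$. This density is at least $-2|w_j|-\eps_jw_j^2$, and its integral is bounded, as one sees by taking for $B$ an extension of~$n$. One can therefore pass to the limit. The same test field, multiplied by a smooth cutoff $\zeta\ge0$, gives
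\begin{equation}\label{eq:boundaryForce}
\int\zeta\,d|\varsigma|\le C_\zeta\big(\mu(\supp\zeta)+\|v\|\big).
\end{equation}
\end{itemize}

\begin{lemma}[Structure of limit states]\label{lem:structure}
There is $\eta_0>0$ with the following property. Let $(\chi,v,\mu,\T)$ be a limit state with bound $\eta_0$ such that $\|\chi-\chi_\flat\|_{L^1}\le\eta_0$ and $|\mu(\overline\Omega)-7|\le\eta_0$. Then $\chi=\chi_{f,g}$ for Lipschitz functions with $0\le f\le\frac18$, $|g|\le\frac18$ and $|f'|,|g'|\le1$. The measure $\mu$ is the sum of the length measures of the five curves $y=0$, $y=\pm f(x)$ and $y=\pm(7-g(x))$. In particular,
\[
\mu(\overline\Omega)=7+2\Lambda(f)+2\Lambda(g).
\]
Moreover, for all Lipschitz functions $\psi$,
\begin{align}
\label{eq:GTg}
\int_0^2\frac{g'\psi'}{\sqrt{1+g'^2}}\,dx&=\int_0^2v(x,7-g(x))\,\psi\,dx,\\
\label{eq:GTf}
\int_0^1\frac{f'\psi'}{\sqrt{1+f'^2}}\,dx&=\int_0^1v(x,f(x))\,\psi\,dx
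\qquad\text{if }\psi=0\text{ on }\{f=0\}.
\end{align}
\end{lemma}

\begin{proof}
We proceed in three steps.

\textit{Step 1: The case $v=0$, $\chi=\chi_\flat$, $\mu(\overline\Omega)=7$.}
The measure $\mu':=\mu-|\nabla\chi_\flat|$ is nonnegative and symmetric, has mass~$2$, and has even density in~$\Omega$. We claim that $\mu'=2\Hm\llcorner\Sigma$.

Let $F$ be the projection of $\T_{yy}$ onto the $y$-axis. Testing~\eqref{eq:stress} with $B=\Psi(y)e_y$ shows that $-F'$ is the projection of $n_y\varsigma$. Since $\varsigma\ge0$, the function $F\ge0$ is nondecreasing on $(-3,10)$ and nonincreasing on $(4,\infty)$. It is therefore constant on $(4,10)$, and by symmetry this constant is its maximum. If the constant were positive, almost every horizontal line with height in $(4,10)$ would meet~$M$. The coarea formula would then give $\mu'(\overline\Omega)\ge6$. Hence $F=0$.

It follows that $n_y\varsigma=0$ and $\T_{yy}=0$, and then $\T_{xy}=0$ by~(a). Now~\eqref{eq:stress} says that $\p_x\T_{xx}=-n_x\varsigma$ in $\R^2$. Thus $\T_{xx}$ is a superposition of length measures of horizontal chords of $\Omega$, at both ends of which $n_y=0$. Such chords have length $1$ or~$2$. By (a) and~(b), $\mu'$ is a sum of such chords with even multiplicities. Its mass and its symmetry leave only $2\Hm\llcorner\Sigma$.

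\textit{Step 2: Localization.}
By a diagonal argument, limits of limit states whose bounds tend to zero are limit states with bound zero. Step~1 therefore implies that $\mu$ is arbitrarily close to $|\nabla\chi_\flat|+2\Hm\llcorner\Sigma$ in the weak-$*$ topology if $\eta_0$ is small.

Let $O:=\{\dist(y,\{0,\pm7\})>\frac18\}$. Let $\zeta(y)$ be a cutoff which equals one on $O$ and vanishes near $0$ and~$\pm7$. For $\psi\ge0$, test~\eqref{eq:stress} with $B=\zeta\Psi(y)e_y$, where $\Psi(y)=\int_{-\infty}^y\psi$. The $L^1$ norms of $v$ on horizontal and vertical lines are bounded by $C\|v\|$. Together with~\eqref{eq:boundaryForce}, this gives for small $\eta_0$
\[
\int\zeta\,\psi(y)\,d\T_{yy}\le C\big(\mu(\supp\zeta)+\|v\|\big)\int_\R\psi\le\frac12\int_\R\psi .
\]
By the coarea formula, $\theta|\tg_y|\le\frac12$ almost everywhere on $M\cap O$. The field $B=\zeta\Psi(x)e_x$ gives $\theta|\tg_x|\le\frac12$ in the same way. Hence $M\cap O$ is a null set.

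Within $O$, the function $\chi$ is therefore locally constant, so it equals~$\chi_\flat$. The measure $\T\llcorner O$ is carried by $\p\Omega$, and $\int\nabla B:d\T=0$ for all tangential fields $B$ supported in~$O$. Taking $B=\psi\,d\,\nabla d$ with $d=\dist(\cdot,\p\Omega)$ gives $n\cdot\T n=0$. By~(a), $\T=n^\perp\otimes n^\perp\operatorname{tr}\T$ on $O$. Taking $B=\psi n^\perp$ shows that $\operatorname{tr}\T$ is a constant multiple of arclength on each arc of $\p\Omega\cap O$. Each arc contains a vertical segment, on which $\T$ vanishes. Thus $\mu(O)=0$.

\textit{Step 3: Graph representation.}
Consider one of the strips $\{|y|<1\}$ and $\{|y-7|<1\}$. Let now $\zeta(y)$ be a cutoff supported in the strip and equal to one near the part of $\supp\mu$ that it contains. The field $B=\zeta\Psi(y)e_y$ is tangential and gives $\int\zeta\psi(y)\,d\T_{yy}\le C\|v\|\int\psi$. Hence $|\tg_y|\le C\eta_0$ holds $\mu$-a.e.\ in the strip. In particular, the walls carry no mass.

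Next take $B=\zeta\Psi(x)e_x$ with $\Psi=0$ at the walls. It follows that $\sum\theta|\tg_x|$, summed over the points of $M$ in the strip with abscissa $x$, differs from its mean in $x$ by at most $C\eta_0$. By Step~2 this mean is close to $3$ in the first strip and close to $1$ in the second. Therefore the integer $\sum\theta$ equals $3$, respectively $1$, for a.e.~$x$.

In the second strip, almost every vertical slice of $\chi$ thus has exactly one jump. In the first strip, the axis has odd density. By symmetry, either this density is $3$ and $M$ has no point above the axis, or it is $1$ and $M$ has exactly one point above the axis, which has density one and is a jump of~$\chi$. Hence $\chi=\chi_{f,g}$ with $f,g\in BV$. The bound on $\tg_y$ and the coarea formula give $|Df|,|Dg|\le C\eta_0\mathcal L^1$, and $\mu$ has the stated form.

Finally, \eqref{eq:GTg} is \eqref{eq:stress} for $B=\psi(x)\zeta_1(y)e_y$. If $\supp\psi\subset\{f>0\}$, we obtain~\eqref{eq:GTf} in the same way, using a cutoff in $y$ that is supported in $(0,1)$ and equals one near the relevant part of the graph. The general case follows by approximating $\psi$ with $(\psi-\kappa)_+-(-\psi-\kappa)_+$ as $\kappa\downarrow0$.
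\end{proof}

The third lemma says that the length of the driver is semiconvex in~$X^*$. It matters that the linear term comes with constant one and that the error is quadratic. Let $\cG$ be the set of Lipschitz functions on $[0,2]$ with $|g|,|g'|\le1$.

\begin{lemma}[Semiconvexity of the length]\label{lem:semiconvex}
There are $\sigma_0>0$ and $C$ with the following property. Let $g\in\cG$ and $v\in X$ satisfy~\eqref{eq:GTg}, and assume $\sigma:=\|v\|\le\sigma_0$. Then for all $\tilde g\in\cG$,
\begin{equation}\label{eq:semiconvex}
\Lambda(g)-\Lambda(\tilde g)\le\sigma s+C\sigma s^2,\qquad s:=\|\chi_g-\chi_{\tilde g}\|_* .
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{eq:GTg}, $\|g''\|_{L^2}\le C\sigma$ and $g'(0)=g'(2)=0$. Put $\varphi:=g-\tilde g$, and define $U\in X$ by $(U,\psi)=\int_0^2\varphi\,\psi(x,7-g(x))\,dx$ for all $\psi\in X$. Uniform convexity of $\Lambda$ on $\cG$ and~\eqref{eq:GTg} give
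\begin{equation}\label{eq:convex}
\Lambda(g)-\Lambda(\tilde g)\le(U,v)-c\|\varphi'\|_{L^2}^2\le\sigma\|U\|-c\|\varphi'\|_{L^2}^2 .
\end{equation}
After even reflection at the walls, $U$ is locally the sum of a harmonic function and of the single layer potential with density $\varphi/\sqrt{1+g'^2}$ on a curve with bounded $C^{1,1/2}$ norm. The Plemelj--Privalov theorem~\cite{Muskhelishvili} therefore yields
\[
\|\nabla U\|_{L^\infty(\{|y-7|\le1\})}\le C\|\varphi\|_{C^{1/2}}\le C\|\varphi\|_{H^1}.
\]
Also, $\|\varphi\|_{L^2}^2=(U,\varphi\zeta_1)\le C\|U\|\|\varphi\|_{H^1}$. Consequently,
\begin{align*}
\|U\|^2=\int_0^2\varphi\,U(x,7-g(x))\,dx
&\le\int_{\Omega^+}(\chi_g-\chi_{\tilde g})U+C\|\varphi\|_{H^1}\|\varphi\|_{L^2}^2\\
&\le\|U\|\big(s+C\|\varphi\|_{H^1}^2\big).
\end{align*}
Since $|\int\varphi|=|\int(\chi_g-\chi_{\tilde g})\zeta_1|\le Cs$, we obtain $\|U\|\le s+Cs^2+C\|\varphi'\|_{L^2}^2$. Inserting this into~\eqref{eq:convex} proves the claim for small~$\sigma_0$.
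\end{proof}

\subsection{The motion of the film}
Let $\delta>0$ be small. For $a\in[1,3]$, let $d_a$ be the signed distance to the interface of $\chi_{\delta a,\delta\gamma(0)}$, positive in the phase~$1$. Let $\phi_\eps^a$ solve~\eqref{eq:CH} with the symmetric initial datum $\phi_*(d_a/\eps)$, and put
\[
e_\eps^a(t):=\tfrac12\big(E_\eps[\phi_\eps^a(t)]-7\big).
\]
The initial data depend continuously on $a$ in $H^1(\Omega)$. By the coarea formula, $e^a_\eps(0)\to\Lambda(\delta\gamma(0))\le C\delta^2$ as $\eps\to0$, uniformly in~$a$. For small $\eps$, we stop the solution when it starts to lose an interface:
\begin{equation}\label{eq:stopping}
S_\eps(a):=\max\big\{t\in[0,T_*]\colon e_\eps^a(t)\ge-\delta^2(2-t/T_*)\big\}.
\end{equation}
The energy is nonincreasing and the threshold is strictly increasing, so $S_\eps$ is continuous in~$a$.

Consider any sequences $\eps_j\to0$ and $a_j\in[1,3]$, and abbreviate $\phi_j:=\phi^{a_j}_{\eps_j}$. We use \eqref{eq:CHenergy}, the compactness theorem of~\cite{Modica}, and the theorems of Arzel\`a--Ascoli and Helly, as in~\cite{Chen}. Along a subsequence,
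\begin{gather*}
a_j\to a,\qquad S_{\eps_j}(a_j)\to S,\qquad e_{\eps_j}^{a_j}(t)\to e(t)\ \text{ for all }t\in[0,T_*],\\
\phi_j\to\chi\ \text{ in }C([0,T_*];L^2(\Omega)),\qquad w_j\wkto u\ \text{ in }L^2(0,T_*;X).
\end{gather*}
The function $e$ is nonincreasing, $E[\chi(t)]\le7+2e(t)\le7+C\delta^2$, and $\langle\p_t\chi,\psi\rangle=-(u,\psi)$ for $\psi\in X$. We measure the film by the continuous functions
\[
V(t):=\int_{\Omega^+}\zeta_0\chi(t),\qquad Q(t):=\int_{\Omega^+}y\,\zeta_0\chi(t),\qquad h(t):=\sqrt{2Q(t)} .
\]
If $\chi(t)=\chi_{f,g}$, then $V=\|f\|_{L^1}$ and $h=\|f\|_{L^2}$. In particular, $h(0)=\delta a$.

From now on, the constants $c,C>0$ depend only on $\Omega$ and~$\gamma$. The symbol $o(\cdot)$ refers to $\delta\to0$. It is uniform in time and over all limits obtained in this way.

\begin{proposition}[Motion of the film]\label{prop:film}
If $\delta$ is small, then for every such limit there is $S'\in[0,S]$ with $S-S'\le C\delta^2$ such that the following holds.
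\begin{itemize}[leftmargin=0.8cm]
\item[i)] \emph{(A visible film follows the flux)} We have $h\le C\delta$ on $[0,S']$. If $0\le t<t'\le S'$ and $h>0$ on $(t,t')$, then
\begin{equation}\label{eq:law}
\big|h(t')-h(t)+\delta\big(m(t')-m(t)\big)\big|\le o(1)\big(h(t)+\delta(t'-t)\big).
\end{equation}
\item[ii)] \emph{(Volume)} $V(t)=h(\min\{t,S'\})+o(\delta)$ for all $t\in[0,S]$.
\item[iii)] \emph{(A thick film does not rupture)} If $t\in[0,S]$ and $V(t)\ge\delta/4$, then $E[\chi(t)]\ge7$.
\item[iv)] \emph{(Hidden film)} If $h=0$ on $[t_1,t_2]\subset(0,S')$, then along a subsequence $\mu_{\eps_j}[\phi_j(t)]\wksto|\nabla\chi(t)|+2\Hm\llcorner\Sigma$ for a.e.\ $t\in(t_1,t_2)$.
\end{itemize}
\end{proposition}

\begin{proof}
We proceed in several steps. Dots denote pointwise time derivatives, which exist almost everywhere.

\textit{Step 1: Good and bad times.}
Put $D:=-\dot e$. By~\eqref{eq:stopping}, $|e|\le C\delta^2$ on $[0,S)$, and hence $\int_0^SD\,dt\le C\delta^2$.

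By Rellich's theorem, the pairs $(w_j(t),\|w_j(t)\|)$ form a tight sequence of maps into $L^2(\Omega^+)\times\R$. The fundamental theorem on Young measures~\cite{Balder} gives, along a subsequence, probability measures $\nu_t$ which are concentrated on the limit points of these pairs for a.e.~$t$. Integrals of nonnegative continuous integrands are lower semicontinuous in this limit, and weak limits are given by barycenters. Using~\eqref{eq:CHenergy} on arbitrary time intervals, we find for a.e.~$t$
\[
u(t)=\int v\,d\nu_t(v,r),\qquad\int r^2\,d\nu_t(v,r)\le D(t),\qquad\|v\|\le r\quad\nu_t\text{-a.e.}
\]
In particular, $\beta:=D-\|u\|^2\ge0$ and
\begin{equation}\label{eq:speed}
\|\chi(t')-\chi(t)\|_*\le\int_t^{t'}\sqrt D\le C\delta,\qquad0\le t\le t'\le S .
\end{equation}
By~\eqref{eq:interpolation}, $\|\chi(t)-\chi_\flat\|_{L^1}\le C\delta^{2/3}$ on $[0,S]$.

Fix a small constant $D_0\le\min\{1,\eta_0^2/4\}$, independent of~$\delta$. After discarding a null set, we call $t\in(0,S)$ \emph{good} if $D(t)\le D_0$ and \emph{bad} otherwise. The bad times have measure at most $C\delta^2$.

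At a good time $\nu_t(\{r\le\eta_0\})>0$, so Lemma~\ref{lem:structure} applies along a subsequence. It gives $\chi(t)=\chi_{f,g}$ with
\begin{equation}\label{eq:good}
e(t)=\Lambda(f)+\Lambda(g),\qquad H:=\max f\le C\delta^{2/3},\qquad\|g\|_{H^1}\le C\delta .
\end{equation}
For the last two bounds we used the $L^1$ estimate above, and \eqref{eq:speed} tested with~$\zeta_1$.

Let $\mathcal A\subset X$ be the closed affine space of all $v$ satisfying \eqref{eq:GTg} and~\eqref{eq:GTf}. For $\nu_t$-a.e.\ $(v,r)$ we have $v\in\mathcal A$ if $r\le\eta_0$, and therefore $\dist(v,\mathcal A)\le2r$ if $r>\eta_0$. Since $\|u\|\le\eta_0/2$, in both cases
\[
\dist(v,\mathcal A)\le C(r-\|u\|)^2\le C\big(r^2-2(v,u)+\|u\|^2\big).
\]
By Jensen's inequality, at each good time we may thus fix
\begin{equation}\label{eq:v}
v\in\mathcal A\quad\text{with}\quad\|u-v\|\le C\beta .
\end{equation}

\textit{Step 2: Splitting of the potential.}
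On $\Omega^+$ put $\chi^0:=\zeta_0\chi$ and $\chi^1:=\chi-\chi^0$. Both belong to $H^1(0,S;X^*)$. Define $u_i\in X$ by $(u_i,\psi)=-\langle\p_t\chi^i,\psi\rangle$. Then $u=u_0+u_1$ and $\|u_i\|\le C\sqrt D$. At a good time, $\chi^1=\chi_g$ and
\begin{equation}\label{eq:support}
\begin{aligned}
(u_0,\psi)&=0&&\text{if }\psi\in X\text{ vanishes on }\{y<H\},\\
(u_1,\psi)&=0&&\text{if }\psi\in X\text{ vanishes on }\{|y-7|<C\delta\}.
\end{aligned}
\end{equation}
To see this, we may assume that $\psi\ge0$ and that $\psi$ is supported on one side of the strip in question. Then $\int\chi^i\psi$ attains its minimum or its maximum in time at the given instant, so its derivative vanishes.

Suppose $\psi\in X$ is harmonic in $\{0<y<3\}$ with the Neumann condition on the walls. By reflection, $|\nabla\psi|\le C\|\psi\|$ in $\{y<1\}$. If $H>0$, \eqref{eq:support} gives
\[
|(u_0,\psi)|=|(u_0,\zeta_0(y/H)\psi)|\le C\sqrt H\,\|u_0\|\,\|\psi\|.
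\]
If $H=0$, then $u_0=0$. We apply this to $\psi=u_1$, and to the element $\psi$ representing the functional $(\zeta_1u_0,\zeta_1\,\cdot\,)$. At good times this gives
\begin{equation}\label{eq:coupling}
\sup_{y<1}|\nabla u_1|\le C\|u_1\|,\quad|(u_0,u_1)|\le C\sqrt H\|u_0\|\|u_1\|,\quad\|\zeta_1u_0\|\le C\sqrt H\|u_0\| .
\end{equation}
The function $u_1+\zeta_1u_0+v-u$ has the same trace as $v$ on the driver. Its norm $\sigma$ satisfies
\begin{equation}\label{eq:sigma}
\sigma\le\|u_1\|+C\sqrt H\|u_0\|+C\beta .
\end{equation}
We choose $D_0$ so small that $\sigma\le\sigma_0$. Then~\eqref{eq:semiconvex} holds with this~$\sigma$.

\textit{Step 3: An energy inequality for the film.}
Let $K(t):=\delta(K_0+t)$ with a constant $K_0\ge1$. For $t\in[0,S)$ define
\begin{equation}\label{eq:envelope}
L(t):=\min_{\tilde g\in\cG}\big\{\Lambda(\tilde g)+K(t)\|\chi^1(t)-\chi_{\tilde g}\|_*\big\},\qquad\cE(t):=e(t)-L(t).
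\end{equation}
The minimum exists by compactness, and $L$ is absolutely continuous. The initial driver $\delta\gamma(0)$ satisfies~\eqref{eq:GTg} with a potential of norm at most $C\delta$. By Lemma~\ref{lem:semiconvex} we can fix $K_0$ such that $L(0)=\Lambda(\delta\gamma(0))$, that is, $\cE(0)=0$. At good times,
\begin{equation}\label{eq:split}
\cE=\Lambda(f)+R,\qquad R:=\Lambda(g)-L\ge0 .
\end{equation}

Let $s(t)$ be the largest value of $\|\chi^1(t)-\chi_{\tilde g}\|_*$ among the minimizers in~\eqref{eq:envelope}. Using a corresponding minimizer as a competitor at earlier times, we get
\begin{equation}\label{eq:Ldot}
\dot L\ge\delta s-k\|u_1\|
\end{equation}
almost everywhere, with $k=K$. In particular,
\begin{equation}\label{eq:bad}
\dot\cE\le-D+C\delta\sqrt D\le-D/2\qquad\text{at bad times.}
\end{equation}

At a good time $t$ with $s=0$ and $\sigma<K$, the bound~\eqref{eq:Ldot} even holds with $k=\sigma$. Indeed, let $\tilde g$ be a minimizer at time $t'$, and let $t'\downarrow t$. Limit points of these $\tilde g$ are minimizers at time $t$, so $\tilde s:=\|\chi_g-\chi_{\tilde g}\|_*\to0$. Once $\sigma(1+C\tilde s)\le K(t)$, Lemma~\ref{lem:semiconvex} and the triangle inequality give
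\[
L(t')\ge L(t)-\sigma(1+C\tilde s)\|\chi^1(t')-\chi^1(t)\|_* ,
\]
which proves the claim. At good times we therefore set $k:=K$ if $s>0$, and $k:=\min\{K,\sigma\}$ if $s=0$.

Now $D=\beta+\|u_0\|^2+\|u_1\|^2+2(u_0,u_1)$, and
\[
-\|u_1\|^2+k\|u_1\|=-(\|u_1\|-k)^2-k(\|u_1\|-k).
\]
We insert \eqref{eq:coupling} and~\eqref{eq:sigma} into $\dot\cE\le-D+k\|u_1\|-\delta s$. Since $k\le C\delta$ and $H$ is small, Young's inequality gives
\[
\dot\cE\le-\tfrac12\big(\beta+\|u_0\|^2+(\|u_1\|-k)^2\big)-\big(k(\sigma-k)+\delta s\big)+C\delta^2H .
\]

We claim that $k(\sigma-k)+\delta s\ge c\delta\sqrt R$. If $s=0$, then $R=0$ and $k\le\sigma$, so this is clear. If $s>0$, Lemma~\ref{lem:semiconvex} gives
\[
0\le R\le(\sigma-K)s+C\sigma s^2 .
\]
This implies both $K(K-\sigma)_+\le CK^2s\le\delta s/2$ and $\sqrt R\le C((\sigma-K)_++s)$. The claim follows since $K\ge\delta$. We have shown that at good times
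\begin{equation}\label{eq:local}
\dot\cE\le-c\cD+C\delta^2H,\qquad\cD:=\beta+\|u_0\|^2+(\|u_1\|-k)^2+\delta\sqrt R .
\end{equation}
Note that $D\le C(\cD+\delta^2)$. The point of~\eqref{eq:local} is that its source term vanishes with the thickness of the film.

\textit{Step 4: The film is flat relative to its thickness.}
At a good time, test~\eqref{eq:GTf} with $\psi=f-\min f$, which is admissible whether or not $f$ has zeros. Since $v=0$ on $\Sigma$, we obtain from \eqref{eq:v} and~\eqref{eq:coupling}
\begin{equation}\label{eq:loj}
\Lambda(f)\le C\int_0^1v(x,f(x))^2dx\le CH\int_{\{0<y<H\}}|\nabla v|^2\le CH(\cD+\delta^2H).
\end{equation}
Moreover, by~\eqref{eq:support},
\begin{equation}\label{eq:Qdot}
\dot Q=-(u_0,y)=-(u_0,\min\{y,H\})=-\int_{\{0<y<H\}}\p_yu_0,\qquad|\dot Q|\le\sqrt{H\cD}.
\end{equation}

Consider a good time at which $\cE>\delta Q$. Then $H^2\le C(Q+\Lambda(f))\le C\cE/\delta$. By \eqref{eq:split} and~\eqref{eq:loj},
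\[
c\delta H^2\le\cE\le CH\cD+C\delta^2H^2+\delta^{-2}\cD^2,
\]
and hence $\cD\ge c\delta^{3/2}H$. Now \eqref{eq:local} and~\eqref{eq:Qdot} give
\[
\dot\cE-\delta\dot Q\le-\tfrac c2\cD+C\delta^2H\le0 .
\]
At bad times the same sign follows from~\eqref{eq:bad} and $|\dot Q|\le C\sqrt D$. The function $\cE-\delta Q$ is negative at $t=0$, and the singular part of its distributional derivative is nonpositive. Therefore $\cE\le\delta Q$ on $[0,S)$.

By~\eqref{eq:split}, times with $\cE<0$ are not good, so $\dot\cE\le0$ almost everywhere on $\{\cE<0\}$. Once negative, $\cE$ thus stays negative. Let $S'$ be the infimum of the times with $\cE<0$, and $S':=S$ if there are none. There are no good times after $S'$, so $S-S'\le C\delta^2$. We have
\begin{equation}\label{eq:flat}
0\le\cE\le\delta Q\ \text{ on }[0,S'),\qquad\osc f\le C\sqrt\delta\,h\ \text{ at good times.}
\end{equation}

\textit{Step 5: Identification of the flux.}
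Let $\psi\in C^1([0,2])$ be fixed. At good times,
\begin{equation}\label{eq:trace}
\int_0^2\psi\,u_1(\cdot,7)\,dx=\int_0^2\psi'g'\,dx+O(\beta)+o(1)(\delta+\sqrt D),
\end{equation}
with errors depending on~$\psi$. Indeed, replacing $u_1$ by $v$ costs $C(\beta+\sqrt{HD})$ by \eqref{eq:v} and~\eqref{eq:coupling}. Moving the trace to the curve $y=7-g$ costs $C\sqrt{\delta D}$. Finally, we apply~\eqref{eq:GTg} and use $\int g'^2\le C\delta^2$.

For fixed $n$, let $A_n:=\int_{\Omega^+}(\chi^1-\chi_\flat)U_{\gamma_n}$, so that $\dot A_n=-\int\gamma_nu_1(\cdot,7)\,dx$. At good times and at $t=0$ we have $A_n=(g,\gamma_n)_Y+O(\delta^{3/2})$. By \eqref{eq:trace} and~\eqref{eq:eigen}, $|\dot A_n+\lambda_nA_n|\le O(\beta)+o(1)(\delta+\sqrt D)$ at good times. At bad times this quantity is $O(D)$. Its time integral is thus $o(\delta)$, which gives $A_n(t)=\delta(\gamma(t),\gamma_n)_Y+o(\delta)$.

At good times, $g/\delta-\gamma(t)$ is therefore bounded in $H^1$, and each of its coefficients in the basis $(\gamma_n)$ is $o(1)$. By weak compactness and~\eqref{eq:mdot},
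\begin{equation}\label{eq:linear}
\int_0^2q'g'\,dx=-\delta\dot m+o(\delta).
\end{equation}

Define $J:=(u_1,\min\{y,1\})$. At good times the horizontal mean of $u_1$ is linear for $0<y<3$, with slope~$J$. The functions $\omega_\delta:=\min\{\omega/(1-C'\delta),1\}$ converge to $\omega$ in~$X$. For a suitable $C'$ they equal one on the second strip in~\eqref{eq:support}. Hence $J=(u_1,\omega_\delta)=\int q\,u_1(\cdot,7)\,dx+o(1)\sqrt D$. By \eqref{eq:trace} and~\eqref{eq:linear}, at good times
\begin{equation}\label{eq:flux}
J=-\delta\dot m+O(\beta)+o(1)(\delta+\sqrt D).
\end{equation}

\textit{Step 6: Proof of item i).}
Consider a good time with $h>0$. By~\eqref{eq:flat}, $f>0$ and $H\le2h$. So $\psi=1$ is admissible in~\eqref{eq:GTf}, which gives $\int_{\{0<y<f\}}\p_yv=0$. Adding this to~\eqref{eq:Qdot} yields
\begin{align*}
\dot Q&=\int_{\{0<y<f\}}\p_y(u_1+v-u)-\int_{\{f<y<H\}}\p_yu_0\\
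&=hJ+O\big(\sqrt\delta\,h\|u_1\|+\beta+\delta^{1/4}\sqrt h\,\|u_0\|\big).
\end{align*}
We use~\eqref{eq:flux}, the bounds $D\le C(\cD+\delta^2)$ and $h\le C\delta^{2/3}$, and Young's inequality to get
\begin{equation}\label{eq:Qlaw}
|\dot Q+\delta\dot m\,h|\le o(\delta)h+C\cD+C\delta^{1/4}\sqrt{h\cD}\le o(\delta)h+\delta^{-3/4}\cD .
\end{equation}

To absorb the last term, put $Z_\pm:=Q\pm\delta^{-4/5}\cE$ and $z_\pm:=\sqrt{2Z_\pm}$ on $[0,S')$. By~\eqref{eq:flat}, $z_-\le h\le z_+$ and $z_\pm=(1+o(1))h$. Combining \eqref{eq:Qlaw} with~\eqref{eq:local}, we find
\[
\pm\big(\dot Z_\pm+\delta\dot m\,z_\pm\big)\le o(\delta)z_\pm
\]
at good times with $h>0$. The same holds at bad times, where $\pm\dot Z_\pm\le C\sqrt D-\delta^{-4/5}D/2\le-1$. The singular part of the derivative of $\pm Z_\pm$ is nonpositive. Hence, on every interval where $h>0$,
\[
\pm\frac{d}{dt}(z_\pm+\delta m)\le o(\delta)\qquad\text{in the sense of distributions.}
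\]
Integration gives~\eqref{eq:law}, first on compact subintervals and then up to the endpoints by continuity of~$h$. Applying~\eqref{eq:law} from time $0$, or from the last preceding zero of $h$, gives $h\le C\delta$.

\textit{Step 7: Proof of items ii) and iii).}
Let $t\in[0,S]$. Choose a good time $t'\le t$ close to the supremum of the good times in $[0,t]$, or $t'=0$ if there are none. Since $\sqrt D\le CD$ at bad times, we can ensure that $t-t'+\int_{t'}^t\sqrt D\le C\delta^2$. By \eqref{eq:speed} and~\eqref{eq:interpolation},
\begin{equation}\label{eq:close}
\|\chi(r)-\chi(t')\|_{L^1}\le C\delta^{4/3}\qquad\text{for all }r\in[t',t].
\end{equation}
We have $t'\le S'$, and the film at time $t'$ satisfies $f=h(t')+o(\delta)$ uniformly, by~\eqref{eq:flat}. Thus $V(t)=h(t')+o(\delta)$. By~\eqref{eq:law}, $h$ varies by $o(\delta)$ on subintervals of $[0,S']$ of length $C\delta^2$; if $h$ has zeros there, one applies~\eqref{eq:law} up to the first zero and from the last one. This proves item~ii).

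Assume now $V(t)\ge\delta/4$. For $r\in[t',t]$, put $G_0(x):=\int_0^1\chi(x,y,r)\,dy$ on $(0,1)$ and $G_1(x):=\int_6^8\chi(x,y,r)\,dy$ on $(0,2)$. Let
\[
\alpha(r):=\big|\{G_0\in\{0,1\}\}\big|+\big|\{G_1\in\{0,2\}\}\big| .
\]
Outside these two sets, every vertical slice contains a jump. Projecting the vector measure $(|\p_y\chi|,\p_x\chi)$ onto the $x$-axis in each of the two rectangles, we get
\begin{equation}\label{eq:slicing}
7+2\big(\Lambda(G_0)+\Lambda(G_1)-\alpha(r)\big)\le E[\chi(r)]\le7+C\delta^2 .
\end{equation}

Suppose that $\alpha(r)\le\delta^2$. Then $\Lambda(G_i)\le C\delta^2$, so $G_i$ oscillates by at most $C\delta\sqrt l+C\delta^2$ on intervals of length~$l$. By~\eqref{eq:close}, $\|G_0-V(t)\|_{L^1}=o(\delta)$ and $\|G_1-1\|_{L^1}\le C\delta$. Together these bounds give $\|G_0-V(t)\|_{L^\infty}=o(\delta)$, and hence
\[
\delta/8\le G_0\le\tfrac12,\qquad|G_1-1|\le\tfrac12 .
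\]
Therefore $\alpha(r)=0$. By Chebyshev's inequality, also $\alpha(r')\le8\delta^{-1}\|\chi(r')-\chi(r)\|_{L^1}$ for all~$r'$. Since $\alpha(t')=0$ and $\chi$ is uniformly continuous in $L^1$, finitely many repetitions give $\alpha(t)=0$. Now~\eqref{eq:slicing} proves item~iii).

\textit{Step 8: Proof of item iv).}
By~\eqref{eq:flat}, $\cE=0$ on $[t_1,t_2]$, so $e=L$ is absolutely continuous there. By~\eqref{eq:bad}, almost every time in this interval is good. At these times $f=0$, and \eqref{eq:local} gives $\beta=0$. Thus
\[
\lim_j\int_{t_1}^{t_2}\|w_j\|^2dt=e(t_1)-e(t_2)=\int_{t_1}^{t_2}D\,dt=\int_{t_1}^{t_2}\|u\|^2dt .
\]
Hence $w_j\to u$ strongly in $L^2(t_1,t_2;X)$. Along a subsequence, $\|w_j(t)\|\to\|u(t)\|\le\eta_0$ for a.e.\ $t\in(t_1,t_2)$. For such $t$, Lemma~\ref{lem:structure} applies to every limit point of $\mu_{\eps_j}[\phi_j(t)]$. Since $f=0$, it identifies this limit point as $|\nabla\chi(t)|+2\Hm\llcorner\Sigma$.
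\end{proof}

\subsection{Proof of Theorem~\ref{theo:main}}
Fix $\delta$ small, depending on~$\eta$. We divide the proof into three steps.

\textit{Step 1: Shooting.}
For small $\eps$, the function
\[
\Phi_\eps(a):=\int_{\Omega^+}\zeta_0\,\phi_\eps^a\big(S_\eps(a)\big),\qquad a\in[1,3],
\]
is continuous. For every limit as in Proposition~\ref{prop:film}, $\Phi_{\eps_j}(a_j)\to V(S)$. If $a=3$, then \eqref{eq:law} and $m\le2$ show that $h$ has no zero, and that $h=\delta(3-m)+o(\delta)$ on $[0,S']$. Hence $V(S)\ge\delta-o(\delta)$. It follows that $\Phi_\eps(3)>\delta/2$ for all small~$\eps$.

By the intermediate value theorem, there are therefore sequences $\eps_j\to0$ and $a_j\in[1,3]$ for which one of the following alternatives holds:
\[
\text{(A)}\ \ a_j=1\text{ and }\Phi_{\eps_j}(a_j)\ge\delta/2\text{ for all }j;
\qquad\text{(B)}\ \ \Phi_{\eps_j}(a_j)=\delta/2\text{ for all }j .
\]
We expect that (A) does not occur, but we do not need to exclude it. Pass to a limit as in Proposition~\ref{prop:film}. Item~i) of the theorem holds by construction.

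\textit{Step 2: The film is present at the final time.}
In both cases $V(S)\ge\delta/2$, so $E[\chi(S)]\ge7$ by item~iii) of the proposition. Suppose that $S_{\eps_j}(a_j)<T_*$ for infinitely many~$j$. By~\eqref{eq:stopping}, the energy at these stopping times is at most $7-2\delta^2$. Lower semicontinuity then gives $E[\chi(S)]\le7-2\delta^2$, a contradiction. Hence $S_{\eps_j}(a_j)=T_*$ for large $j$, and $|e|\le C\delta^2$ on $[0,T_*]$. This proves item~ii).

Moreover, $S'\ge T_*-C\delta^2$ and $h(S')=V(T_*)+o(\delta)$. Let $(t_0,S']$ be the maximal interval on which $h>0$. By~\eqref{eq:law} and $m(T_*)=\frac12$,
\begin{equation}\label{eq:final}
h(t)=V(T_*)+\delta\big(\tfrac12-m(t)\big)+o(\delta)\qquad\text{for }t\in[t_0,S'].
\end{equation}
Define $t_3\in(\tau_+,T_*)$ by $m(t_3)=\frac23$. Then~\eqref{eq:final} shows that $t_0<t_3$ and that $h\ge\delta/3-o(\delta)$ on $[t_3,S']$. Items ii) and~iii) of the proposition now give item~iv) of the theorem.

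\textit{Step 3: The film is hidden during an interval.}
By~\eqref{eq:law}, $h$ can leave the value zero only at a time where $\dot m\le o(1)$. Likewise, it can arrive at zero only at a time where $\dot m\ge-o(1)$.

In case~(A), $h=\delta(1-m)+o(\delta)$ up to the first zero of~$h$. By~\eqref{eq:m}, this zero occurs no later than $\tau_-+o(1)$, and $h$ cannot leave zero before $\tau_0-o(1)$. Thus $h=0$ on the middle third of $[\tau_-,\tau_0]$.

In case~(B), \eqref{eq:final} reads $h=\delta(1-m)+o(\delta)$ on $[t_0,S']$. Hence $t_0\ge\tau_+-o(1)$ and $h(t_0)=0$. By~\eqref{eq:m}, $h$ cannot arrive at zero after $\tau_0+o(1)$. Thus $h=0$ on the middle third of $[\tau_0,\tau_+]$.

In either case, let $[t_1,t_2]$ be that middle third. Item~iv) of the proposition gives item~iii) of the theorem along a subsequence. This completes the proof.\qed

\end{document}
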